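# On the Generic Simplicity and the Jordan Blocks of Pollicott–Ruelle Resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ generate a mixing Anosov flow. We prove that the products of its generalized resonant states with its generalized coresonant states are linearly independent on every open set. It follows that any finite group of nonzero Pollicott–Ruelle resonances can be perturbed as freely as the spectrum of a real matrix, using time changes supported in any prescribed open set. Consequently, all resonances of a generic transitive Anosov flow are simple. The same holds for generic volume preserving Anosov flows, and for generic contact Anosov flows in dimension three. We also show that Jordan blocks of every size occur arbitrarily close to the geodesic flow of any closed oriented hyperbolic surface.

**Key words.** Anosov flow, Pollicott–Ruelle resonance, generic simplicity, Jordan block, Puiseux series

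**AMS subject classifications.** 37D20, 37C30, 47A55, 15A21

## 1. Introduction

Let $X$ be a smooth Anosov vector field on a closed connected manifold $M$, with flow $\varphi_t$. The resolvent
$$(\lambda-X)^{-1}f=\int_0^\infty e^{-\lambda t}f\circ\varphi_t\,dt,\qquad \operatorname{Re}\lambda>0,$$
continues meromorphically to $\mathbb C$ as an operator from smooth functions to distributions [4, 10, 11]. Its poles are the *Pollicott–Ruelle resonances*. They are eigenvalues of a non-selfadjoint realization of $X$, so they can be multiple and can carry Jordan blocks. In an expansion of correlations, a block of size $k$ produces terms $t^{k-1}e^{\lambda t}$ in place of pure exponentials.

The problem addressed here is whether all resonances of a generic Anosov flow are simple. Generic simplicity is classical for Laplace eigenvalues and for scattering resonances. For Anosov flows it has, to our knowledge, remained open. The obstacle is that first order perturbation theory involves the product of a resonant state and a coresonant state. Both are in general distributions, and knowing their supports does not tell us that the product is nonzero.

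### Main Results

Our starting point is Welters' analysis [22] of a Jordan block of an analytic matrix $A(\varepsilon)$. There, everything depends on one number, the pairing of $A'(0)$ with a left and a right eigenvector. When it is nonzero, one can solve for the parameter in terms of the eigenvalue, and the block splits completely.

For the time change $(1+\varepsilon b)X$, and a resonance $\lambda_0$ with resonant state $u$ and coresonant state $v$, this *generic condition* reads
$$\lambda_0\int_M b\,uv\neq0. \tag{1.1}$$
Theorem 2.1 shows that, for a mixing flow and $\lambda_0\ne0$, it can always be met. In fact all such pairings, including those between generalized states, can be prescribed independently. We can therefore solve for the perturbation in terms of the whole matrix that represents a group of resonances (Theorem 3.1). Generic simplicity follows, together with algebraic independence of the nonzero resonances (Corollary 3.2).

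The new ingredient is a dynamical substitute for unique continuation. The product $uv$ is the restriction of $u\otimes v$ to the diagonal of $M\times M$. If it vanishes, then $u\otimes v$ also vanishes on every image of the diagonal under $\varphi_t\times\varphi_{-t}$. Near a periodic point these images accumulate on the product of an unstable leaf and a stable leaf. There the two factors depend on separate variables, so one of them must vanish.

### Example

Let $X$ generate the geodesic flow of a closed oriented hyperbolic surface of Euler characteristic $\chi$. For every integer $n\ge2$, the point $-n$ is a resonance of multiplicity at least $(2n-1)|\chi|$, and no Jordan block of $X$ has size greater than two [13]. Corollary 3.2 removes all multiplicities by an arbitrarily small time change. In the other direction, the example in §3 gives, for every $k$, an arbitrarily small time change whose resolvent has a pole of order exactly $k$. Both effects can also be produced by perturbing the contact form.

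### Comparison to Known Results

Generic simplicity was proved by Uhlenbeck [20] for Laplace eigenvalues and by Klopp and Zworski [16] for scattering resonances. In those settings the states are functions that obey unique continuation. Theorem 3.1 is a versality statement in the sense of Arnold [1]. Its analogue for the Laplacian can fail [7], although only on a set of metrics of infinite codimension [12]. For nonzero resonances of mixing Anosov flows it never fails.

The dependence of resonances on the flow was studied in [2, 4, 8], and we use those results. Weich [21] proved that each resonant state of a transitive flow has full support. We borrow his disintegration along leaves in Lemma 4.1. His theorem concerns one state at a time and gives no information on products.

The closest work we know is that of Cekić, Delarue, Dyatlov and Paternain [5]. For hyperbolic three-manifolds they prove that certain products of resonant and coresonant forms at $\lambda=0$ are nonzero, and use this to lower a multiplicity by perturbation. Their proof relies on the hyperbolic geometry. Jordan blocks at $\lambda=0$ for one-forms were produced by time changes in [6]. Our results concern functions, hold at all nonzero resonances, and require no algebraic structure.

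### Overview

Section 2 states that the generic condition can always be satisfied. Section 3 contains the main theorem and its corollaries. Section 4 gives the proofs. Appendix A states the quoted results, and Appendix B proves two standard technical facts in the form we need.

### Notation

Spaces of functions, forms and vector fields carry the $C^\infty$ topology. Write $TM=\mathbb RX\oplus E_s\oplus E_u$, and let $W^s(p)$, $W^u(p)$ be the strong stable and unstable leaves through $p$. We call $X$ *mixing* if all these leaves are dense. Let $N^s,N^u\subset T^*M$ be the annihilators of $\mathbb RX\oplus E_s$ and $\mathbb RX\oplus E_u$.

The generalized resonant and coresonant spaces are
$$U(\lambda)=\{u:\ \operatorname{WF}(u)\subset N^s,\ (X-\lambda)^ku=0\text{ for some }k\},$$
$$V(\lambda)=\{v:\ \operatorname{WF}(v)\subset N^u,\ (X^t-\lambda)^kv=0\text{ for some }k\}.$$
Here $u$ is a distribution, $v$ is a distributional density, and $X^t=-\mathcal L_X$. We fix a smooth volume in order to regard densities as functions, but the flow acts on them as densities. Since $N^s\cap N^u=0$, the product $uv$ is defined. The multiplicity of $\lambda$ is $\dim U(\lambda)$, and $\lambda$ is *simple* if this equals one.

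For a finite set $S$ of resonances, put $U_S=\bigoplus_{\lambda\in S}U(\lambda)$ and $V_S=\bigoplus_{\lambda\in S}V(\lambda)$. By (A1) these spaces are finite dimensional and dual to each other under $\int uv$. We call $S$ *admissible* if it is nonempty, closed under conjugation, and does not contain $0$. In that case we fix real dual bases $u_1,\dots,u_m$ and $v_1,\dots,v_m$, and let $A_0$ be the matrix of $X$ on $U_S$.

## 2. The Generic Condition

The following theorem is proved in §4.1.

**Theorem 2.1.** *Let $X$ be a mixing Anosov vector field, $S$ a finite set of resonances, and $O\subset M$ a nonempty open set.*

(i) *The multiplication map $U_S\otimes V_S\to\mathcal D'(O)$ is injective. In particular, the product of a nonzero resonant state and a nonzero coresonant state has support $M$.*

(ii) *If $S$ is admissible, then the map*
$$b\longmapsto\Big(\int b\,(Xu_j)\,v_i\Big)_{i,j}$$
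*sends $C_c^\infty(O;\mathbb R)$ onto $\mathbb R^{m\times m}$.*

(iii) *Suppose that $\dim M=3$ and that $X$ is the Reeb field of a contact form $\alpha$. Let $Y_a$ be the derivative at $\varepsilon=0$ of the Reeb field of $(1+\varepsilon a)\alpha$. If $S$ is admissible, then the map*
$$a\longmapsto\Big(\int (Y_au_j)\,v_i\Big)_{i,j}$$
*sends $C_c^\infty(O;\mathbb R)$ onto $\mathbb R^{m\times m}$.*

## 3. Determination of the Perturbation from the Resonances

Let $S$ be admissible. Surround its points by small disjoint closed discs of equal radius that contain no other resonance. For a vector field $X'$ near $X$, the resonances of $X'$ in these discs form the *$S$-group*. The *reduced operator* of $X'$ is its restriction to the sum of the corresponding generalized resonant spaces.

**Theorem 3.1.** *Let $X$ be mixing, $S$ admissible, and $O$ a nonempty open set. There are $b_1,\dots,b_{m^2}\in C_c^\infty(O;\mathbb R)$ and a real analytic map $B\mapsto\varepsilon(B)\in\mathbb R^{m^2}$, defined for small $B\in\mathbb R^{m\times m}$ and vanishing at $0$, such that the reduced operator of*
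$$X_B=\Big(1+\sum_k\varepsilon_k(B)\,b_k\Big)X$$
*is similar to $A_0+B$.*

*If $X$ is the Reeb field of $\alpha$ and $\dim M=3$, one may instead take $X_B$ to be the Reeb field of $(1+\sum_k\varepsilon_k(B)a_k)\alpha$, for suitable $a_k\in C_c^\infty(O;\mathbb R)$. In that case we assert $|\varepsilon(B)|\le C\|B\|$ in place of analyticity.*

**Corollary 3.2.** *Each of the following Baire spaces contains a residual set on which all resonances are simple and the nonzero resonances are algebraically independent over $\mathbb Q$:*

(a) *the transitive Anosov vector fields on $M$;*

(b) *the time changes $\{aX: a>0\}$ of a given transitive Anosov vector field;*

(c) *the Anosov vector fields that preserve a given smooth volume;*

(d) *the contact forms with Anosov Reeb flow, when $\dim M=3$.*

**Corollary 3.3.** *Let $X$ be mixing, and let $\lambda_0\neq0$ be a resonance with a single Jordan block of size $m\ge2$. Choose a basis of $U(\lambda_0)$ with $(X-\lambda_0)u_1=0$ and $(X-\lambda_0)u_j=u_{j-1}$ for $j\ge2$, and let $v_1,\dots,v_m$ be the dual basis. Then $\int b\,u_1v_m\ne0$ for an open dense set of $b\in C_c^\infty(O;\mathbb R)$.*

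*For such $b$ and small $\varepsilon\neq0$, the resonances of $(1+\varepsilon b)X$ near $\lambda_0$ are simple. They are the branches of a convergent series*
$$\lambda_0+\sum_{k\ge1}\alpha_k\,\varepsilon^{k/m},$$
*where*
$$\alpha_1^m=\lambda_0\int b\,u_1v_m,\qquad
\alpha_2=\frac{1}{m\alpha_1^{m-2}}\int b\,(\lambda_0u_1v_{m-1}+\lambda_0u_2v_m+u_1v_m).$$

**Remark 3.4.** We do not treat geodesic flows under perturbations of the metric alone, contact perturbations in dimension at least five, or non-transitive flows. Nor do we treat resonances on differential forms, so the conjecture of [5] on the resonance at zero is not addressed.

### Example

Return to the hyperbolic surface of §1. Given $k$, choose $n$ so that the multiplicity $m$ of $-n$ is at least $k$, and take $S=\{-n\}$. In a real Jordan basis, $A_0=-nI+N$, where $N$ has zeros and ones on the superdiagonal. Let $N_0$ have only ones there, and for small $\delta>0$ put
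$$B=\delta(N_0-N)+\delta\operatorname{diag}(0,\dots,0,1,2,\dots,m-k).$$
The matrix $A_0+B$ is bidiagonal with nonzero superdiagonal entries, so each eigenvalue has one Jordan block. The value $-n$ occurs exactly $k$ times on its diagonal. By Theorem 3.1, the resolvent of $X_B$ has a pole of order exactly $k$ at $-n$.

## 4. Proofs

We first prove Theorem 2.1, then Theorem 3.1, and finally the corollaries.

### 4.1. Proof of Theorem 2.1

A covector in $N^s$ that annihilates $E_u$ is zero. Hence a distribution with wavefront set in $N^s$ can be restricted to strong unstable leaves. Likewise, one with wavefront set in $N^u$ can be restricted to strong stable leaves.

**Lemma 4.1.** *Let $X$ be mixing and $p$ periodic. Let $U$ be a finite dimensional, flow invariant space of distributions with wavefront sets in $N^s$. If the restriction of $u\in U$ to $W^u(p)$ vanishes near $p$, then $u=0$. The same holds for densities, with $N^u$ and $W^s(p)$.*

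*Proof.* Let $\tau$ be the period of $p$. Let $U_0\subset U$ consist of the elements whose restrictions vanish near $p$. As $U_0$ is finite dimensional, they all vanish on one neighborhood $W_0$ of $p$ in the leaf. The map $\varphi_\tau$ fixes $p$ and preserves the leaf, so $\varphi_\tau^*U_0=U_0$. Thus $u$ vanishes on every $\varphi_{n\tau}(W_0)$, and these sets exhaust $W^u(p)$.

Take a foliation box $(\Phi_z,\rho_z)$ as in (A3), and a test function $\psi$ supported in it. Put
$$I(z)=\langle\Phi_z^*u,\ \rho_z\,\psi\circ\Phi_z\rangle .$$
By Proposition B.1, $I$ is continuous. It vanishes whenever the plaque $\Phi_z$ lies in $W^u(p)$, which happens for a dense set of $z$. Hence $I\equiv0$.

Now approximate $u$ by smooth functions in $\mathcal D'_{N^s}$ [14, Theorem 8.2.3]. By Proposition B.1, the corresponding functions of $z$ converge to $I$ uniformly. The integration formula in (A3) therefore gives $\langle u,\psi\rangle=\int I(z)\,dz=0$.

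For densities, reverse time. The action on densities differs from composition by a positive smooth factor, which does not affect vanishing. ∎

Fix a periodic point $p\in O$, of period $\tau$. Put
$$F(x,y)=(\varphi_\tau x,\varphi_{-\tau}y),\qquad \Delta(x)=(x,x),\qquad \Gamma=(N^s\times N^u)\setminus0 .$$
The cone $\Gamma$ is closed and $F$-invariant. It contains $\operatorname{WF}(u\otimes v)$ whenever $u\in U_S$ and $v\in V_S$. Both the diagonal and $W^u(p)\times W^s(p)$ are noncharacteristic for $\Gamma$.

**Lemma 4.2.** *Let $\mathcal W$ be a finite dimensional vector space and $L$ an invertible linear map of $\mathcal W$. Let $Q$ be a linear map from $\mathcal W$ to distributional differential forms on $M\times M$ with wavefront sets in $\Gamma$. Suppose that, for a fixed positive smooth function $\jmath$,*
$$(F^{-1})^*Q(w)=\jmath\,Q(Lw)\qquad\text{for all }w\in\mathcal W. \tag{4.1}$$
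*If $\Delta^*Q(w)=0$ on $O$ for some $w\ne0$, then there is $w_\infty\neq0$ such that the pullback of $Q(w_\infty)$ to $W^u(p)\times W^s(p)$ vanishes near $(p,p)$.*

*Proof.* Choose a hypersurface $\Sigma\subset O$ through $p$ transverse to $X$, and let $D=\Delta(\Sigma)$. All covectors in $\Delta^*\Gamma$ annihilate $X$, so $\Sigma$ is noncharacteristic for $\Delta^*\Gamma$. We may therefore compose the two pullbacks, and $Q(w)$ pulls back to zero on $D$.

At the fixed point $(p,p)$ of $F$, split the tangent space into
$$E=E_u\times E_s,\qquad E'=(\mathbb RX\oplus E_s)\times(\mathbb RX\oplus E_u).$$
The eigenvalues of $dF$ have modulus greater than one on $E$, and at most one on $E'$. A vector $(\xi,\xi)\in E'$ has $\xi\in\mathbb RX$, so $TD\cap E'=0$. Also $\dim D=\dim M-1=\dim E$.

Proposition B.2 now gives embeddings $\iota_n$ of a fixed ball into $F^n(D)$. They converge in $C^\infty$ to an embedding $\iota$ onto a neighborhood of $(p,p)$ in $W^u(p)\times W^s(p)$.

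Since $Q(w)$ pulls back to zero on $D$, the form $(F^{-n})^*Q(w)$ pulls back to zero on $F^n(D)$. By (4.1), this form is a positive smooth multiple of $Q(L^nw)$. Hence
$$\iota_n^*Q(w_n)=0,\qquad w_n=L^nw/\|L^nw\|.$$
Along a subsequence, $w_n$ converges to a unit vector $w_\infty$. Proposition B.1 gives $\iota^*Q(w_\infty)=0$. ∎

*Proof of* (i). Take $\mathcal W=U_S\otimes V_S$, let $Q(u\otimes v)$ be the distribution $u(x)v(y)$, and let $L=\varphi_{-\tau}^*\otimes\varphi_\tau^*$. Then (4.1) holds, with $\jmath$ the reciprocal of the Jacobian of $\varphi_\tau$ at $y$. Moreover, $\Delta^*Q$ is the multiplication map.

Suppose that multiplication is not injective on $O$. Lemma 4.2 gives $w_\infty\ne0$ whose restriction vanishes on a product $W_1\times W_2$ of neighborhoods of $p$ in $W^u(p)$ and $W^s(p)$. By Lemma 4.1, the restriction maps $U_S\to\mathcal D'(W_1)$ and $V_S\to\mathcal D'(W_2)$ are injective. So is their tensor product, and this is a contradiction.

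*Proof of* (ii). If the map is not onto, there is a nonzero real matrix $(c_{ij})$ such that $\sum c_{ij}(Xu_j)v_i=0$ on $O$. Since $0\notin S$, the distributions $Xu_j$ form a basis of $U_S$. This contradicts (i).

*Proof of* (iii). Use the invariant volume $\alpha\wedge d\alpha$. Differentiating the equations that define the Reeb field gives
$$Y_a=-aX+Z,\qquad \alpha(Z)=0,\qquad i_Zd\alpha=da-(Xa)\alpha .$$
It follows that $(Zu)\,\alpha\wedge d\alpha=\alpha\wedge du\wedge da$. Integrating by parts, and using $du\wedge d\alpha=(Xu)\,\alpha\wedge d\alpha$, we obtain
$$\int (Y_au)\,v=-\int a\,\big[\alpha\wedge du\wedge dv+2(Xu)v\,\alpha\wedge d\alpha\big]. \tag{4.2}$$

Define a two-form on $M\times M$ by
$$Q(u\otimes v)=du\wedge dv-\alpha\wedge\big((Xu)\,dv-(Xv)\,du\big)+2(Xu)v\,d\alpha,$$
where $u$ and $\alpha$ are pulled back from the first factor and $v$ from the second. Then $\Delta^*Q(u\otimes v)$ is the contraction with $X$ of the bracket in (4.2). Since the flow preserves $\alpha$, identity (4.1) holds with the same $L$ as before and $\jmath=1$.

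If the map in (iii) is not onto, then $\Delta^*Q(w)=0$ on $O$ for some $w\neq0$. Let $w_\infty=\sum c_{ij}\,u_j\otimes v_i\neq0$ be given by Lemma 4.2. The leaves are curves, and $\alpha$ pulls back to zero on $W^u(p)$. So on some product $W_1\times W_2$ of small arcs,
$$\sum c_{ij}\,(u_j|_{W_1})'\otimes(v_i|_{W_2})'=0, \tag{4.3}$$
where primes denote derivatives along the arcs.

Suppose that $u\in U_S$ and $(u|_{W_1})'=0$. Then $u$ equals a constant $\kappa$ on $W_1$. Lemma 4.1, applied to the space $U_S\oplus\mathbb C1$, gives $u=\kappa$ on $M$. Constants belong to $U(0)$, and $0\notin S$, so $u=0$. The same argument applies to $V_S$. Thus both factors in (4.3) are linearly independent families, and this contradicts $w_\infty\ne0$. ∎

### 4.2. Proof of Theorem 3.1

We first reduce the $S$-group to a matrix.

**Lemma 4.3.** *Let $S$ be admissible, and let $X_\varepsilon=X+\sum_k\varepsilon_kY_k+O(|\varepsilon|^2)$ be a smooth finite dimensional family of real vector fields. For small $\varepsilon$, the reduced operator is represented by a real matrix $A(\varepsilon)$ with $A(0)=A_0$. This matrix is continuous in $\varepsilon$ and differentiable at $0$, and*
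$$\partial_{\varepsilon_k}A_{ij}(0)=\int(Y_ku_j)\,v_i. \tag{4.4}$$
*If $X_\varepsilon=(1+\sum_k\varepsilon_kb_k)X$, then $A(\varepsilon)$ is real analytic.*

*Proof.* Take the spaces $H^1\subset H^0$ of (A2), with $R$ so large that the discs lie in $\operatorname{Re}\lambda>-R$. Let $\Pi(\varepsilon)$ be the Riesz projector of the $S$-group. It has rank $m$, and it commutes with complex conjugation on smooth functions.

Since $\Pi(0)=\sum_j u_j\langle\,\cdot\,,v_j\rangle$ is bounded on $H^0$, each $\langle\,\cdot\,,v_i\rangle$ is a continuous functional on $H^0$. Real Friedrichs mollifiers converge strongly both on $H^0$ and in $\mathcal D'_{N^s}$. So this functional is real on real elements $w$, and it equals $\int wv_i$ when $\operatorname{WF}(w)\subset N^s$.

Choose real smooth functions $f_j$ with $\Pi(0)f_j=u_j$. By (A2), the real distributions $\Pi(\varepsilon)f_j$ are bounded in $H^1$. By the resolvent identity, they are continuous in $H^0$. Hence they are weakly continuous in $H^1$.

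The matrix $\langle\Pi(\varepsilon)f_j,v_i\rangle$ is real and close to the identity. Applying its inverse, we get a real basis $u_j(\varepsilon)$ of the range of $\Pi(\varepsilon)$ that is weakly continuous in $H^1$ and satisfies $\langle u_j(\varepsilon),v_i\rangle=\delta_{ij}$. Let $A(\varepsilon)$ be the matrix of $X_\varepsilon$ in this basis.

We have $X^tv_i=\sum_l(A_0)_{il}v_l$, so $\langle Xu_j(\varepsilon),v_i\rangle=(A_0)_{ij}$. Therefore
$$A_{ij}(\varepsilon)=\langle X_\varepsilon u_j(\varepsilon),v_i\rangle=(A_0)_{ij}+\langle(X_\varepsilon-X)u_j(\varepsilon),v_i\rangle .$$
As $X_\varepsilon-X$ is a smooth family of operators from $H^1$ to $H^0$, continuity and (4.4) follow.

For time changes, the domain $\{u\in H^0:X_\varepsilon u\in H^0\}$ does not depend on $\varepsilon$, even for small complex $\varepsilon$. The family is thus holomorphic of type (A) [15, §VII.2]. So $u_j(\varepsilon)$ is analytic in the graph norm, and $A(\varepsilon)$ is analytic. ∎

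By Theorem 2.1(ii), we can choose $b_1,\dots,b_{m^2}$ so that the matrices (4.4), with $Y_k=b_kX$, form a basis of $\mathbb R^{m\times m}$. Then $\Lambda=dA(0)$ is invertible. The analytic inverse function theorem solves $A(\varepsilon)=A_0+B$ for $\varepsilon=\varepsilon(B)$.

In the contact case, choose the $a_k$ by Theorem 2.1(iii), so that $\Lambda$ is again invertible. Write $A(\varepsilon)=A_0+\Lambda\varepsilon+r(\varepsilon)$, where $r$ is continuous and $r(\varepsilon)=o(|\varepsilon|)$. For small $B$, the map $\varepsilon\mapsto\Lambda^{-1}(B-r(\varepsilon))$ sends the closed ball of radius $2|\Lambda^{-1}B|$ into itself. Brouwer's theorem gives a fixed point, which we take as $\varepsilon(B)$. ∎

### 4.3. Proof of Corollaries 3.2 and 3.3

We begin with Corollary 3.2. Each of the four spaces is open in a Fréchet space, and so is a Baire space. In case (a) this uses structural stability.

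*The resonance at zero.* For a transitive Anosov flow, the time averages of a continuous function $f$ converge Lebesgue almost everywhere to $\int f\,d\mu$, where $\mu$ is the SRB measure [3]. By dominated convergence, $\lambda(\lambda-X)^{-1}f\to\int f\,d\mu$ in $\mathcal D'(M)$ as $\lambda\downarrow0$. The residue at $0$ therefore has rank one, and $0$ is always simple.

*Openness.* Fix $R\in\mathbb N$ and a nonzero polynomial $P\in\mathbb Z[z_1,\dots,z_k]$. List the nonzero resonances with $|\lambda|\le R$, repeated according to multiplicity. Let $\mathcal G(P,R)$ be the set of flows for which $P$ is nonzero at every $k$-tuple taken from distinct positions of this list.

Suppose that flows outside $\mathcal G(P,R)$ converge to $X$. By (A2), a subsequence of the offending tuples converges to a tuple of resonances of $X$, again taken from distinct positions. No entry tends to $0$, because $0$ is a simple resonance of every flow in the sequence and of the limit. So $X\notin\mathcal G(P,R)$, and $\mathcal G(P,R)$ is open.

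*Density in cases* (a), (b) *and* (d). We may assume that $X$ is mixing. In case (d) this is automatic, by (A3). In the other cases, make a small time change near one periodic orbit so that its period has irrational ratio to the period of another orbit. The new flow is not a suspension with constant roof, so it is mixing by (A3).

Choose $R'>R$ such that no resonance has modulus $R'$. Let $S$ consist of the nonzero resonances in $|\lambda|<R'$, and let $m$ be their total multiplicity. If $m<k$, then $X\in\mathcal G(P,R)$ already.

Otherwise, let $z_1,\dots,z_m$ be the eigenvalues of an $m\times m$ matrix, and form the product of $P(z_{i_1},\dots,z_{i_k})$ over all tuples of distinct indices. This product is symmetric in the eigenvalues, so it is a polynomial in the matrix entries. It is nonzero at some real diagonal matrix, and hence it is nonzero at $A_0+B$ for arbitrarily small real $B$.

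By Theorem 3.1 and (A2), the nonzero resonances of $X_B$ in $|\lambda|<R'$ are exactly the eigenvalues of $A_0+B$. Thus $X_B\in\mathcal G(P,R)$.

*Density in case* (c). A volume preserving Anosov flow is transitive, so case (b) gives $aX\in\mathcal G(P,R)$ with $a$ close to $1$. The field $aX$ preserves the volume $a^{-1}\mathrm{vol}$, which we rescale to have the original total mass. Moser's theorem [18] carries this volume to $\mathrm{vol}$ by a diffeomorphism close to the identity. Conjugation does not change resonances or multiplicities, so density follows.

The intersection of the countably many sets $\mathcal G(P,R)$ is residual. On it, the choice $P=z_1-z_2$ gives simplicity, and the remaining polynomials give algebraic independence. This proves Corollary 3.2.

For Corollary 3.3, Theorem 2.1(i) shows that $b\mapsto\int b\,u_1v_m$ is a nonzero continuous linear functional on $C_c^\infty(O;\mathbb R)$. The complement of its kernel is open and dense.

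Apply Lemma 4.3 with $S=\{\lambda_0,\bar\lambda_0\}$ and $X_\varepsilon=(1+\varepsilon b)X$. In the given Jordan basis, the entries of $A'(0)$ in the block of $\lambda_0$ are
$$a_{ij}=\int b\,(\lambda_0u_j+u_{j-1})\,v_i,\qquad u_0:=0 .$$
In particular, $a_{m,1}=\lambda_0\int b\,u_1v_m\neq0$. Statement (A4) now gives the series and both coefficients. ∎

## Appendix A

We collect the quoted results. Throughout, $X$ is a smooth Anosov vector field.

**(A1) Resonant states** [9, §5.1], [10], [11]. The spaces $U(\lambda)$ and $V(\lambda)$ are finite dimensional, and they are nonzero exactly when $\lambda$ is a resonance. The pairing $\int uv$ puts them in duality. In dual bases, the residue of the resolvent at $\lambda$ is $\sum_j u_j\langle\,\cdot\,,v_j\rangle$. The order of the pole is the size of the largest Jordan block of $X$ on $U(\lambda)$.

**(A2) Uniform anisotropic spaces** [2], [8, §6]. For every $R>0$, there are a neighborhood $\mathcal U$ of $X$ and anisotropic Sobolev spaces $C^\infty\subset H^1\subset H^0\subset\mathcal D'$, whose orders differ by one, with the following properties.

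- Smooth functions are dense in both spaces, and pseudodifferential operators of order zero are bounded on both.
- Smooth vector fields map $H^1$ to $H^0$, continuously in the vector field.
- For $X'\in\mathcal U$ and $\operatorname{Re}\lambda>-R$, the resolvent of $X'$, taken with maximal domain on either space, is the meromorphically continued resolvent.
- This resolvent is locally bounded in $(X',\lambda)$ away from resonances.
- The total multiplicity inside a contour that avoids the resonances is locally constant in $X'$.

**(A3) Foliations.** A transitive Anosov flow has dense periodic points. It is either mixing or a suspension with constant roof [19]. A contact Anosov flow is transitive and has nonintegrable $E_s\oplus E_u$, so it is mixing.

The strong unstable foliation has smooth conditional densities [17], [21]. More precisely, every point has a neighborhood that is the image of a homeomorphism $(y,z)\mapsto\Phi_z(y)$ defined on a product of balls. Each $\Phi_z$ is a smooth embedding onto an open piece of a strong unstable leaf. There are positive smooth functions $\rho_z$ such that $z\mapsto\Phi_z$ and $z\mapsto\rho_z$ are continuous in the $C^\infty$ topology, and
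$$\int f\,d\mathrm{vol}=\iint f(\Phi_z(y))\,\rho_z(y)\,dy\,dz$$
for $f$ supported in the neighborhood.

**(A4) Perturbation of a Jordan block** [22, Theorems 2.1 and 3.1, Corollary 3.3]. Let $A(\varepsilon)$ be an analytic matrix, and let $\lambda_0$ be an eigenvalue of $A(0)$ with a single Jordan block of size $m\geq2$. Let $a_{ij}$ be the entries of $A'(0)$ in that block, in a Jordan basis. If $a_{m,1}\ne0$, then the eigenvalues near $\lambda_0$ are the $m$ branches of a convergent series $\lambda_0+\sum_{k\ge1}\alpha_k\varepsilon^{k/m}$, with
$$\alpha_1^m=a_{m,1},\qquad \alpha_2=\frac{a_{m-1,1}+a_{m,2}}{m\alpha_1^{m-2}}.$$

## Appendix B

The first proposition is Hörmander's pullback theorem with a varying map. The second is the inclination lemma, with neutral directions allowed. We write $\mathcal D'_\Gamma$ for the distributions with wavefront set in a closed cone $\Gamma$, with convergence as in [14, §8.2]. A map $\iota$ is *noncharacteristic* if $d\iota^t\zeta\ne0$ for all $\zeta\in\Gamma$ over its image.

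**Proposition B.1.** *Let $\Omega\subset\mathbb R^d$ be open. Suppose that $w_n\to w$ in $\mathcal D'_\Gamma$, that $\iota_n\to\iota$ in $C^\infty(\Omega)$ with $\iota$ noncharacteristic, and that $\chi_n\to\chi$ in $C_c^\infty(\Omega)$. Then, for large $n$, the map $\iota_n$ is noncharacteristic near the support of $\chi_n$, and*
$$\langle\iota_n^*w_n,\chi_n\rangle\to\langle\iota^*w,\chi\rangle .$$
*The same holds for differential forms.*

*Proof.* By a partition of unity, we may assume that the $\chi_n$ are supported near one point, and that the $w_n$ are supported in a small ball of a chart $\mathbb R^N$. There is then a closed cone $K\subset\mathbb R^N$ whose interior contains all directions of $\Gamma$ over that ball, such that $|d\iota_n^t\zeta|\ge c|\zeta|$ on the support of $\chi_n$ for $\zeta\in K$ and large $n$.

As in the proof of [14, Theorem 8.2.4],
$$\langle\iota_n^*w_n,\chi_n\rangle=(2\pi)^{-N}\int\widehat{w_n}(\zeta)\,I_n(\zeta)\,d\zeta,\qquad I_n(\zeta)=\int\chi_n(y)\,e^{i\iota_n(y)\cdot\zeta}\,dy .$$
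The functions $I_n$ are uniformly bounded. By nonstationary phase, they decrease rapidly in $K$, uniformly in $n$. The functions $\widehat{w_n}$ have a uniform polynomial bound, and they decrease rapidly outside $K$, uniformly in $n$. Dominated convergence finishes the proof. For forms, argue componentwise. ∎

**Proposition B.2.** *Let $F$ be a smooth diffeomorphism with a fixed point $q$. Let $E\oplus E'$ be an invariant splitting of the tangent space at $q$, with eigenvalues of modulus greater than one on $E$ and at most one on $E'$. Let $W$ be a smooth invariant submanifold tangent to $E$ at $q$. Let $D$ be a smooth submanifold through $q$ whose tangent space is complementary to $E'$. Then there are embeddings of a fixed ball into $F^n(D)$ that converge in $C^\infty$ to an embedding onto a neighborhood of $q$ in $W$.*

*Proof.* Choose coordinates $(\xi,\eta)$ centered at $q$ in which $W=\{\eta=0\}$ and $E'=\{\xi=0\}$. Write $F=(f,g)$, so that $g(\xi,0)=0$ and $dF(0)=\operatorname{diag}(F_1,F_2)$.

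Choose numbers $\theta<1<\beta$ with $\theta\beta<1$, and norms for which $\|F_1^{-1}\|<\theta$ and $\|F_2\|<\beta$. After rescaling the norm in $\eta$, the manifold $D$ is locally the graph of a function $h_0$ with $h_0(0)=0$ and $\|dh_0\|\le1$.

We use the graph transform on a small ball $|\xi|\le r$. Suppose that $h_n(0)=0$ and $\|dh_n\|\le1$. If $r$ is small, independently of $n$, then $\xi\mapsto f(\xi,h_n(\xi))$ has an inverse $\sigma_n$ that maps the ball into itself, with $\sigma_n(0)=0$ and $\|d\sigma_n\|\le\theta$. Define
$$h_{n+1}=g(\sigma_n,h_n\circ\sigma_n).$$
Its graph lies in the image under $F$ of the graph of $h_n$.

For small $r$ we have $\|\partial_\eta g\|+\|\partial_\eta f\|\le\beta$ and $(\|\partial_\xi g\|+\beta)\theta\le1$ in the region $|\xi|,|\eta|\le r$. The second inequality gives $\|dh_{n+1}\|\le1$. Since $g(\xi,0)=0$, the first gives $|h_{n+1}(\xi)|\le\beta|h_n(\sigma_n\xi)|$. Hence $|h_n(\xi)|\le(\beta\theta)^n|\xi|$, and $h_n\to0$ uniformly.

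For $k\ge2$, differentiate the identity $h_{n+1}(f(\xi,h_n(\xi)))=g(\xi,h_n(\xi))$ a total of $k$ times. This gives
$$\|d^kh_{n+1}\|_\infty\le\beta\theta^k\,\|d^kh_n\|_\infty+C_k,$$
where $C_k$ depends only on $F$ and on bounds for the lower order derivatives of $h_n$ and $h_{n+1}$. As $\beta\theta^k<1$, induction on $k$ bounds every derivative uniformly in $n$. By the Arzelà–Ascoli theorem, $h_n\to0$ in $C^\infty$. The required embeddings are $\xi\mapsto(\xi,h_n(\xi))$. ∎
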